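# (1+ε)-Approximate Regression and Near-Optimal Coresets for Symmetric Norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song, Wang, Yang, Zhang and Zhong gave an input-sparsity time algorithm for symmetric norm regression with approximation ratio √d·mmc·polylog n, and asked whether ratio 1+ε is possible. We obtain ratio 1+ε for every symmetric norm in time Õ(nd + poly(d/ε)). The time improves to Õ(nnz(A) + poly(d/ε)) unless the norm is within a factor poly(d/ε) of ℓ∞. For all symmetric norms we obtain ratio O(√d) in input-sparsity time. We also construct one weighted sample of rows that preserves all symmetric norms at once, and show that its size is optimal up to logarithmic factors.

## 1. Introduction

A norm ‖·‖ on ℝⁿ is *symmetric* if it is invariant under permutations and sign changes of the coordinates. Given A ∈ ℝ^{n×d} and b ∈ ℝⁿ, we want to minimize ‖Ax−b‖.

Normalize so that ‖e₁‖ = 1. Let 1_k be the vector of k ones followed by zeros, and put

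$$\varphi(k)=\|1_k\|,\qquad \mu=\max_{1\le j\le k\le n}\frac{\varphi(j)/\sqrt j}{\varphi(k)/\sqrt k}.$$

The *maximum modulus of concentration* mmc [3] is the maximum, over k ≤ n, of the ratio between the maximum and the median of the norm on the Euclidean unit sphere of ℝᵏ. Lemma 5 shows that μ = O(√log n)·mmc and μ² ≤ n/φ(n).

### Previous results

**General symmetric norms.** Song et al. [19] achieve ratio √d·mmc·polylog n in time Õ(nnz(A) + poly(d)). To my knowledge, this has remained the best such bound.

**Orlicz norms and sums of losses.** For Orlicz norms of at most quadratic growth, [19] achieves ratio 1+ε, improving on [1]. Musco, Musco, Woodruff and Yasuda [17] handle growth of degree p with samples of d^{max(2,1+p/2)}·poly(ε⁻¹ log n) rows. Jambulapati, Lee, Liu and Sidford [13] obtain Õ(d/ε²) rows for a broad class of sums of losses with at most quadratic growth, extending the ℓ_p theory [4, 12].

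**Dense inputs.** Linear programs [5] and convex finite sums with barrier access [16] can be solved to high accuracy in time Õ(nd + poly(d)). This covers ℓ∞ and the top-k norm. Faster algorithms are known for rows with two nonzero entries [14].

The results in the last two groups rely on a formulation as a sum over rows. A general symmetric norm does not come in that form.

### New results

We count arithmetic operations on reals. We write nnz(A) for n plus the number of nonzero entries, and Õ hides powers of log(nd/ε).

The norm is given by an oracle. Its input is a vector described by O(ε⁻¹ log n) values and their multiplicities. It returns the norm and a subgradient with respect to these values. Our algorithms make only poly(ε⁻¹ log(nd)) calls, and the time inside the oracle is not counted.

**Theorem 1.** There is an absolute constant c₀ such that, for every symmetric norm and every ε ∈ (0,1), each of the following can be computed with probability at least 0.9:

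- **(a)** a (1+ε)-approximate solution in time Õ(nnz(A) + μ²(d/ε)^{c₀});
- **(b)** a (1+ε)-approximate solution in time Õ(nd + (d/ε)^{c₀});
- **(c)** an O(√d)-approximate solution in time Õ(nnz(A) + d^{c₀}).

**Corollary 2.** Ratio 1+ε is achievable in time Õ(nnz(A) + poly(d/ε)) in each of these cases:

1. φ(n) ≥ (d/ε)^{c₀};
2. mmc ≤ n^{1/2−δ} for a constant δ > 0;
3. nnz(A) ≥ nd/polylog n.

*Proof.* Case 1 follows from (a) and μ² ≤ n/φ(n). Case 2 follows from (a) and the inequality n^{1−2δ}P ≤ n + P^{1/(2δ)}. Case 3 is (b). ∎

For example, for the top-k norm the ratio in [19] is about √(dn/k). We obtain 1+ε in input-sparsity time for all k ≥ poly(d/ε).

For nonnegative integer weights ω₁,…,ω_n, define y^ω ∈ ℝⁿ as follows. List each |y_i| exactly ω_i times and keep the n largest entries, padding with zeros if necessary.

**Theorem 3.**

**(a)** Given A and ε ∈ (0,1), in time Õ(nnz(A) + poly(d)) one can compute weights ω such that the following holds with probability at least 0.99. Only O(dε⁻² log⁹(2n)) weights are nonzero, and *simultaneously for every symmetric norm and every x*,

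$$\big|\,\|(Ax)^\omega\|-\|Ax\|\,\big|\le \varepsilon\mu\,\|Ax\|.$$

In particular, Õ(dμ²/ε²) rows suffice for relative error ε.

**(b)** Let M ≥ 1, let ε be at most a small constant, let d ≥ c log(M/ε) for a large constant c, and let n ≥ dM²/ε². There are a symmetric norm with μ ≤ 2M and a matrix A for which relative error ε requires Ω(dM²/(ε² log² n)) nonzero weights.

**Limitations.** If A is sparse and φ(n) < (d/ε)^{c₀}, we obtain ratio 1+ε, but not in input-sparsity time. Such norms are close to ℓ∞, since ‖y‖∞ ≤ ‖y‖ ≤ φ(n)‖y‖∞. I know of no input-sparsity (1+ε)-approximation even for ℓ∞ itself. Also, unlike the sketch in [19], our sample depends on A. The constant c₀ is not optimized.

### Ideas and credit

We control a symmetric norm through a geometric sequence of top-k norms, as in Chakrabarty and Swamy [7]. The coreset uses Huber-type Lewis weights [13], the contraction argument of Cohen and Peng [12], repeated halving as in [11], and chaining in the style of [4]. The new ingredient is a norm-independent error bound for all top-k norms (Proposition 8).

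The solver performs Bregman projections onto nested convex sets, in the spirit of Haugazeau's method. Part (b) also uses constraint sampling as in Clarkson [9] and the dyadic change detection of [5]. The new point there is that a logarithmic barrier on a *small sample* of the rows makes the slacks of *all* rows change only Õ(n) times in total, with no poly(1/ε) factor.

## 2. Preliminaries

In Sections 2–4, Λ is any number at least log₂(2n). "With high probability" means with failure probability 2^{−cΛ}, for a constant c as large as we wish.

We use four standard facts.

- **Leverage scores** [10, 11]. For a matrix M with d columns and at most 2n rows, in time Õ(nnz(M) + poly(d)) one can with high probability approximate every leverage score within a factor 2. In the same time one can approximate MᵀM within a factor 2 in the semidefinite order.
- **Maurey's lemma.** In a Euclidean space, a convex combination of vectors of length at most a is within a/√m of an average of m of them, with repetitions allowed.
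- **Dual Sudakov inequality** [18]. Let p be a seminorm on a Euclidean space and g a standard Gaussian vector in it. A Euclidean ball of radius a is covered by exp(O(a²(𝔼p(g))²/δ²)) p-balls of radius δ.
- **Ky Fan dominance** [2]. Let y^↓ list the |y_i| in nonincreasing order, continued by zeros, and let T_k(y) = y^↓₁+…+y^↓_k. If T_k(y) ≤ T_k(z) for all k, then ‖y‖ ≤ ‖z‖.

Put τ_k(y) = φ(k)T_k(y)/k. Dominance gives

$$\varphi(k)\,y^\downarrow_k\le\tau_k(y)\le\|y\|.\tag{1}$$

It also shows that φ(k) is nondecreasing and φ(k)/k is nonincreasing.

**Lemma 4.** Let ε, η ≥ 0. Let 𝒩 ⊆ [n] be such that every k ∈ [n] has some N ∈ 𝒩 with N ≤ k ≤ (1+ε)N. If τ_N(y) ≤ τ_N(z) + η for all N ∈ 𝒩, then ‖y‖ ≤ (1+ε)²(‖z‖ + 2Λη).

*Proof.* For such k and N, the quantities τ_k and τ_N are within a factor 1+ε of each other. Hence τ_k(y) ≤ (1+ε)²(τ_k(z)+η) for every k.

Let v be the sum of 1_N/φ(N) over the powers of two N ≤ n. Then ‖v‖ ≤ Λ. Considering the largest power of two not exceeding k shows that τ_k(v) ≥ 1/2. Since T_k is additive on nonnegative nonincreasing vectors, y is dominated by (1+ε)²(z^↓+2ηv). ∎

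Our errors will be measured by the norm

$$K_k(y)=\min\{\|u\|_1+\sqrt k\,\|v\|_2:\ y=u+v\}.$$

It is nondecreasing in k, and T_k ≤ K_k.

**Lemma 5.** We have μ = O(√Λ)·mmc and μ² ≤ n/φ(n). Moreover,

$$\frac{\varphi(k)}kK_k(y)\le2\mu\sqrt\Lambda\,\|y\|,\qquad K_k(y)\le2\sqrt{n/k}\;T_k(y).\tag{2}$$

*Proof.* Let j ≤ k. On the unit sphere of ℝᵏ, the maximum of the norm is at least φ(j)/√j. The median is O(φ(k)√(Λ/k)), because the median of ‖·‖∞ is O(√(Λ/k)). This proves the first claim. For the second,

$$\frac{k\varphi(j)^2}{j\varphi(k)^2}\le\frac{k\varphi(j)}{\varphi(k)^2}\le\frac k{\varphi(k)}\le\frac n{\varphi(n)}.$$

For (2), let u consist of the k largest entries of y in absolute value. For j > k we have

$$y^\downarrow_j\le \|y\|/\varphi(j)\le\mu\|y\|\sqrt{k/j}\,/\varphi(k).$$

Summing squares and using (1) gives the first inequality. The bound y^↓_j ≤ T_k(y)/k gives the second. ∎

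The values of φ at powers of two determine μ within a factor 2, so our algorithms may use μ.

## 3. Splitting the rows into layers

**Lemma 6.** In time Õ(nnz(A) + poly(d)), with high probability, one can compute sets [n] = S₁ ⊃ … ⊃ S_{H+1} = ∅ with |S_{h+1}| ≤ |S_h|/2, and weights wʰ ∈ (0,1]^{S_h}, with the following property. Put

$$C_h=S_h\setminus S_{h+1},\quad m_h=|S_h|,\quad\kappa_h=\max\Big\{1,\frac{m_h}{128d}\Big\},\quad\|y\|_{(h)}^2=\sum_{i\in S_h}w^h_iy_i^2 .$$

Then every y in the column space of A satisfies

$$w_i^h|y_i|\le\frac{\|y\|_{(h)}}{\sqrt{\kappa_h}}\quad(i\in S_h),\qquad|y_i|\le\frac{\|y\|_{(h)}}{\sqrt{\kappa_h}}\quad(i\in C_h).\tag{3}$$

*Proof.* We construct one layer and omit the index h. Write a_i for the rows of A. For positive weights w on S, let

$$q_i(w)=a_i^\top\Big(\sum_{j\in S}w_ja_ja_j^\top\Big)^{+}a_i .$$

By Cauchy–Schwarz, y_i² ≤ q_i(w)·Σ_j w_j y_j². The numbers w_i q_i(w) are leverage scores, so each is at most 1 and their sum is at most d.

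If m ≤ 128d, take w = 1 and C = S. Otherwise define

$$\Phi(w)_i=\min\{1,(16\kappa q_i(w))^{-1/2}\}.$$

In the metric dist(w,w′) = max_i |log₂(w_i/w′_i)|, the map Φ is a ½-contraction. Iterate it from w = 1, using factor-2 estimates of the q_i. Each evaluation then has error at most ½ in this metric.

The residual e = dist(w,Φ(w)) is initially at most Λ. One iteration replaces it by at most ½ + (e+½)/2. After O(1 + log Λ) iterations, w is therefore within a factor 4 of Φ(w). This gives w_i²q_i ≤ 1/κ, which is the first part of (3).

If q_i > 1/(16κ), then w_i q_i ≥ ¼(q_i/(16κ))^{1/2} > 1/(64κ). So there are at most 64κd = m/2 such rows. Let C consist of the rows whose estimate of q_i is at most 1/(8κ). Then |C| ≥ m/2, and q_i ≤ 1/κ on C. ∎

Note that H ≤ Λ and m_h/κ_h ≤ 128d.

Let E_h be the restriction of the column space to S_h. Let Π_h be the projection of ℝ^{S_h} onto E_h that is orthogonal for ‖·‖_{(h)}. By (3), and since the weights are at most 1,

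$$\|\Pi_he_i\|_{(h)}\le\kappa_h^{-1/2},\qquad\|\Pi_hv\|_{(h)}\le\|v\|_2.\tag{4}$$

Consequently,

$$y=u+v\in E_h\quad\Longrightarrow\quad\|y\|_{(h)}\le\|u\|_1/\sqrt{\kappa_h}+\|v\|_2.\tag{5}$$

**Lemma 7.** In the same time, with high probability, one can compute:

1. a Euclidean seminorm |·| on ℝᵈ with |x| ≤ ‖Ax‖ ≤ O(dΛ)|x|;
2. for any given r ∈ [n], a set X of at most 128dr rows such that |y_i| ≤ 13√d·T_r(y)/r for all y = Ax and all i ∉ X.

*Proof.* (1) For y = Ax, put z_h = φ(m_h)‖y‖_{(h)}/√m_h. By (5) with v = 0, and by (1), we have z_h ≤ √(128d)·‖y‖. By (3),

$$\|y\|\le\sum_h\varphi(m_h)\|y_{C_h}\|_\infty\le\sqrt{128d}\sum_hz_h.$$

Hence (Σ z_h²)^{1/2} is within a factor √(128dΛ) of ‖Ax‖. Approximate this quadratic form spectrally and rescale.

(2) Let X be the first S_h of size at most 128dr. A row i ∉ X lies in a layer C_h with κ_h > r. Apply (5), taking for u the r largest entries of y_{S_h} in absolute value. Then ‖v‖₂ ≤ √m_h·T_r(y)/r, and (3) gives |y_i| ≤ (1+√(128d))·T_r(y)/r. ∎

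## 4. One coreset for all symmetric norms

**Proposition 8.** Let γ ∈ (0,1]. In time Õ(nnz(A) + poly(d)), with high probability, one can compute integer weights ω with O(dΛ⁶/γ²) nonzero entries such that

$$|T_k(y^\omega)-T_k(y)|\le\gamma K_k(y)\qquad\text{for all }y=Ax\text{ and all }k\in[n].$$

We first fix one layer, omitting h, and one k. Define

$$B=\{y_C:\ y=Ax,\ K_k(y)\le1\},\quad\delta_0=\frac1{\sqrt{\kappa\min(\kappa,k)}},\quad D(\delta)=\frac{\Lambda}{\kappa\delta\min(1,k\delta)}.$$

By (3) and (5), B ⊆ [−δ₀,δ₀]^C. Checking the cases k ≥ κ and k < κ shows that D(δ) ≥ Λ for δ ≤ δ₀. All nets below are in ℓ∞ and are subsets of the set they cover.

**Lemma 9.** For 0 < δ ≤ δ₀, the set B has a δ-net of size exp(O(D(δ))).

*Proof.* If y = Ax and K_k(y) ≤ 1, then y_S = Πu + Πv with ‖u‖₁ ≤ 1 and ‖v‖₂ ≤ k^{−1/2}. By (4) and Maurey's lemma, Πu is within √δ of an average of ⌈1/(κδ)⌉ vectors from {0, ±Πe_i}. So the vectors y_S are covered by exp(O(D(δ))) Euclidean balls in E of radius √δ + k^{−1/2}.

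Let g be a standard Gaussian vector in E. By (3), each g_i with i ∈ C has variance at most 1/κ, so 𝔼‖g_C‖∞ = O(√(Λ/κ)). By the dual Sudakov inequality, the restriction of each ball to C is covered by

$$\exp\Big(O\Big(\frac{\Lambda(\delta+1/k)}{\kappa\delta^2}\Big)\Big)=\exp(O(D(\delta)))$$

cubes of radius δ/2. Choose a point of B in each cube that meets B. ∎

**Lemma 10.** Let γ ∈ (0,1] and let c be a large constant. Suppose 1/p is an integer and p ≥ min{1, cΛ³/(κγ²)}. Independently for each i ∈ C, set ω_i = 1/p with probability p, and ω_i = 0 otherwise. With high probability,

$$|T_k(y^\omega)-T_k(y)|\le3\gamma\qquad\text{for all }y\in B.$$

*Proof.* We may assume p < 1, so γ ≥ 1/n. Both functions are k-Lipschitz in ℓ∞ and vanish at 0. We may therefore also assume δ₀ > γ/k.

Put δ_j = 2^{−j}δ₀, and let J be the first index with δ_J ≤ γ/k. Then J = O(Λ) and δ_J > γ/(2k). Let Y be a δ_J-net of B from Lemma 9. It suffices to prove error at most γ on Y.

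*Reduction to linear sums.* We use the identity

$$T_k(y^\omega)=\min_{u\ge0}\Big(ku+\sum_i\omega_i(|y_i|-u)_+\Big).\tag{6}$$

The minimum is attained at the k-th largest entry of y^ω. We claim that, with high probability, this entry lies in U(y) = {y^↓₁,…,y^↓_{2k}} for every y ∈ Y.

This is automatic if 2k > |C|. Otherwise, by the Chernoff bound, the 2k largest coordinates of |y| receive total weight at least k except with probability e^{−kp/4}. Since kp ≥ cΛ²D(δ_J)/4, a union bound over Y proves the claim.

The minimum for unit weights is also attained in U(y). It therefore suffices to show that |Σ(ω_i−1)v_i| ≤ γ for every v in

$$V=\{(|y|-u)_+:\ y\in Y,\ u\in U(y)\}.$$

*Chaining.* Each v ∈ V has at most 2k nonzero entries, and ‖v‖₁ ≤ T_{2k}(y) ≤ 2. A net for y and a grid for u give a δ_j-net V_j of V of size exp(O(D(δ_j))). We can take V₀ = {0} and V_J = V.

Write v as the sum, over j = 1,…,J, of the differences Δ between its nearest points in V_j and V_{j−1}. At level j there are exp(O(D(δ_j))) possible differences. Each satisfies

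$$\|\Delta\|_\infty\le3\delta_j,\qquad\|\Delta\|_1\le12\min(1,k\delta_j),\qquad\|\Delta\|_2^2\le36\,\delta_j\min(1,k\delta_j).$$

By Bernstein's inequality and a union bound, with high probability all of them satisfy

$$\Big|\sum_i(\omega_i-1)\Delta_i\Big|=O\Big(\|\Delta\|_2\sqrt{\frac{D(\delta_j)}p}+\frac{\delta_jD(\delta_j)}p\Big)=O\Big(\sqrt{\frac\Lambda{\kappa p}}+\frac\Lambda{\kappa p\gamma}\Big)=O\Big(\frac\gamma{\sqrt c\,\Lambda}\Big).$$

For large c, the sum over the J levels is at most γ. ∎

*Proof of Proposition 8.* Sample every layer as in Lemma 10, with γ/(3Λ) in place of γ. The probability p does not depend on k, and making 1/p an integer at most doubles it. The expected number of sampled rows is Σ_h O(m_hΛ⁵/(κ_hγ²)) = O(dΛ⁶/γ²). By the Chernoff bound, this size bound holds with high probability.

By homogeneity and a union bound, the error for T_j on each layer is at most γK_j(y)/Λ, for every j ∈ [n]. Finally,

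$$T_k(y)=\max\Big\{\sum_hT_{k_h}(y_{C_h}):\ \sum_hk_h\le k\Big\},$$

and the same formula holds with weights. Since K_{k_h} ≤ K_k and H ≤ Λ, the total error is at most γK_k(y). ∎

*Proof of Theorem 3(a).* By Proposition 8 and (2), every symmetric norm satisfies

$$|\tau_k(y^\omega)-\tau_k(y)|\le2\gamma\mu\sqrt\Lambda\,\|y\|.\tag{7}$$

Apply Lemma 4 in both directions, with 𝒩 = [n] and its parameter ε equal to 0. This bounds the error in the norm by 4γμΛ^{3/2}‖y‖. Take Λ = log₂(2n) and γ = ε/(4Λ^{3/2}). ∎

*Proof of Theorem 3(b).* We use a counting argument, as in subspace sketch lower bounds [15]. Take the norm ‖y‖₂ + M‖y‖∞, for which μ ≤ 1+M. Its normalization is irrelevant here.

Let N = ⌊(M/(10ε))²⌋. Random signs give unit vectors v₁,…,v_N ∈ {±d₀^{−1/2}}^{d₀}, with d₀ = O(log N), such that |⟨v_i,v_j⟩| ≤ ½ for i ≠ j. For I ⊆ [N], let A_I have i-th row v_i if i ∈ I, and 0 otherwise.

The Gram matrix A_IᵀA_I takes at most (2N+1)^{d₀²} ≤ 2^{N/2} values. So at least 2^{N/2} sets I share one Gram matrix. Form all block-diagonal matrices with ⌊d/d₀⌋ blocks from this family, padded with zeros to size n×d.

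Take two such matrices A ≠ A′. After possibly swapping them, some block has row v_i in A and a zero row in A′. Let x equal v_i on that block and 0 elsewhere. Then

$$\|Ax\|_2=\|A'x\|_2\le\sqrt N,\qquad\|Ax\|_\infty=1,\qquad\|A'x\|_\infty\le\tfrac12 .$$

The two norms differ by at least M/2, and both are at most M/(5ε). No number approximates both with relative error ε.

Now suppose ω has at most m nonzero entries. The function x ↦ ‖(Ax)^ω‖ is determined by the positions of the sampled nonzero rows and by their weights capped at n. So at most (n²+1)^m functions arise. If m rows suffice for every matrix in the family, then m log₂(n²+1) ≥ ⌊d/d₀⌋N/2. ∎

## 5. A cutting-plane method with slowly moving iterates

From now on ε is at most a small constant, Λ = log₂(2nd/ε), and η = ε/Λ. It suffices to obtain ratio 1+O(ε).

### Setup

Append −b as a column and rename the matrix A and its width d. Then OPT = min{‖Ax‖ : x_d ≥ 1}.

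Compute |·| from Lemma 7. If its kernel contains a vector with x_d ≠ 0, that vector gives an exact solution. Otherwise, delete redundant columns so that |·| is a norm. The computable number λ₀ = min{|x| : x_d ≥ 1} satisfies λ₀ ≤ OPT ≤ O(dΛ)λ₀. For the analysis, fix x\* with ‖Ax\*‖ = 1 and x\*_d = 1/OPT.

Define N₀ = 0 and N_{j+1} = min{n, max{N_j+1, ⌊(1+ε)N_j⌋}}, ending at N_L = n. Then L = O(ε⁻¹ log(2n)), and {N₁,…,N_L} satisfies the hypothesis of Lemma 4.

For ζ ∈ ℝ^L, let z(ζ) ∈ ℝⁿ equal ζ_j/φ(N_j) on the positions in (N_{j−1}, N_j]. Define the linear functions

$$Z_j(\zeta)=\frac{\varphi(N_j)}{N_j}\sum_{i\le N_j}z(\zeta)_i\ \le\ \tau_{N_j}(z(\zeta)).$$

Averaging (Ax\*)^↓ over each block gives ζ\* with Z_j(ζ\*) = τ_{N_j}(Ax\*) and ‖z(ζ\*)‖ ≤ 1. By (1), ζ\* ∈ [0,1]^L.

The solver works with points ξ = (x,ζ,θ), where θ ∈ ℝ, and with the Euclidean norm |ξ|² = |x|² + ‖ζ‖₂²/L + θ². The variable θ matters only in Section 6.

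Let α ≥ 1. Convex functions f₁(x,θ),…,f_L(x,θ) are *α-surrogates* if, for some θ\* ∈ [0,2] and every j:

- **(S1)** τ_{N_j}(Ax) ≤ αf_j(x,θ) + η‖Ax‖ for all x and θ;
- **(S2)** f_j(x\*,θ\*) ≤ τ_{N_j}(Ax\*) + 2η;
- **(S3)** |f_j(x,θ) − f_j(x′,θ′)| ≤ 2‖A(x−x′)‖ + |θ−θ′|.

Write ξ\* = (x\*,ζ\*,θ\*), so that |ξ\*|² ≤ 6.

The solver may also be given a multiset R of O(ndΛ)-Lipschitz linear forms s_i(ξ) with s_i(ξ\*) ≥ 2η. Averages over an empty R are 0. For any linear form s_i, put

$$\chi_i(\xi,\xi')=\min\Big\{1,\ \frac{(s_i(\xi')-s_i(\xi))^2}{\max(s_i(\xi),\eta)^2}\Big\}.$$

### The algorithm

Define the convex functions

$$F_0(\xi)=\|z(\zeta)\|-1-\eta,\qquad F_j(\xi)=f_j(x,\theta)-Z_j(\zeta)-3\eta\quad(1\le j\le L).$$

All of them are at most −η at ξ\*. Since ‖z(ζ)‖ ≤ ‖ζ‖₁ ≤ L|ξ|, the function F₀ is L-Lipschitz. All the F_j are G-Lipschitz for some G with L ≤ G = O(dΛ+L). Put ν = η²/(2G²).

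A *run* with guess λ starts from

$$P_0=\{\xi:\ |\xi|\le3,\ x_d\ge1/\lambda,\ s_i(\xi)\ge\eta\ \ (i\in R)\}$$

and uses the potential

$$\Psi(\xi)=|\xi|^2-\operatorname*{avg}_{i\in R}\ln s_i(\xi).$$

At step t = 0, 1, … it does the following.

1. Find ξ_t ∈ P_t such that ⟨∇Ψ(ξ_t), ξ−ξ_t⟩ ≥ −ν for all ξ ∈ P_t.
2. Look for j with F_j(ξ_t) > η, testing F₀ only if there is no such j ≥ 1. If there is none, return x/x_d, where x is the first component of ξ_t.
3. Take a subgradient g of F_j at ξ_t, and set P_{t+1} = P_t ∩ {ξ : F_j(ξ_t) + ⟨g, ξ−ξ_t⟩ ≤ 0}.

**Lemma 11.**

1. Any solution returned by a run has cost at most (1+O(ε))αλ.
2. Suppose λ ≥ (1+ε)OPT. Then the run returns within Q = poly(dΛ/ε) steps, where Q does not depend on the surrogates or on R. It calls the norm oracle poly(Λ/ε) times. Apart from evaluating the f_j and one subgradient, each step takes poly(d,Λ,1/ε,|R|) time.
3. In such a run, for any family of time intervals [u,t] with disjoint interiors,

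$$\sum_{[u,t]}\ \operatorname*{avg}_{i\in R}\chi_i(\xi_u,\xi_t)=O(\Lambda).$$

*Proof.* (1) At termination, let y = Ax and z = z(ζ). Then ‖z‖ ≤ 1+2η, and (S1) gives

$$\tau_{N_j}(y)\le\tau_{N_j}(\alpha z)+4\alpha\eta+\eta\|y\|.$$

By Lemma 4, ‖y‖ ≤ (1+ε)²(α(1+2η) + 8αε + 2ε‖y‖). Hence ‖y‖ ≤ (1+O(ε))α. Finally, x_d ≥ 1/λ.

(2) Every x satisfies |x_d| ≤ ‖Ax‖/OPT. Together with the Lipschitz bounds, this shows that a ball of radius 2^{−O(Λ)} about ξ\* lies in P₀, and that all F_j are nonpositive on it. By convexity, this ball lies in every P_t.

On P₀, the function Ψ varies by O(Λ) and has a 2^{O(Λ)}-Lipschitz gradient. The ellipsoid method [6] therefore finds, in poly(d,L,Λ) iterations, a point of P_t whose value is within any prescribed 2^{−O(Λ)} of the minimum. For high enough accuracy, this point satisfies the condition in step 1. Indeed, a short move toward a violating ξ would decrease Ψ by at least ν²2^{−O(Λ)}.

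For all a > 0 we have a − 1 − ln a ≥ ¼ min{1,(a−1)²}. If u < t, then ξ_t ∈ P_u. Applying this inequality with a = s_i(ξ_t)/s_i(ξ_u), and using step 1 at time u, gives

$$\Psi(\xi_t)-\Psi(\xi_u)\ \ge\ |\xi_t-\xi_u|^2+\tfrac14\operatorname*{avg}_{i\in R}\chi_i(\xi_u,\xi_t)-\nu.\tag{8}$$

Each cut forces |ξ_{t+1}−ξ_t| ≥ η/G, so it increases Ψ by at least ν. The run therefore has at most Q = O(Λ/ν) steps.

Each evaluation of F₀ either ends the run or produces a cut that increases Ψ by at least η²/(2L²). Hence there are O(ΛL²/η²) oracle calls.

(3) Sum (8) over the intervals. The sequence Ψ(ξ_t) is increasing and varies by O(Λ), and Qν = O(Λ). ∎

We abort any run that finds no point of P_t, or that exceeds the bounds on steps, oracle calls and time valid for λ ≥ (1+ε)OPT. Binary search over the guesses λ₀(1+ε)^i uses O(Λ) runs. It ends with a successful guess that either equals λ₀ or is 1+ε times a failed guess. That guess is at most (1+ε)²OPT. Thus **α-surrogates yield a (1+O(ε))α-approximation.**

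The function x ↦ τ_k((Ax)^ω) is a seminorm. If ω has m nonzero entries, its values at k = N₁,…,N_L and one subgradient can be found by sorting in time Õ(md+L).

### Proof of Theorem 1(a)

Apply Proposition 8 with γ a small constant times η/(μ√Λ), and put f_j = τ_{N_j}((Ax)^ω). By (7), |f_j − τ_{N_j}(Ax)| ≤ η‖Ax‖. Hence these are 1-surrogates. They involve Õ(dμ²/ε²) rows. Run the solver with R empty. ∎

### A sample for large k

For parts (b) and (c), put r = ⌈d²Q/η²⌉. If n ≤ poly(dΛ/ε), the exact surrogates f_j = τ_{N_j}(Ax) are fast enough. So we may assume that n exceeds any fixed such polynomial, and in particular that n > r.

Apply Proposition 8 with γ = η√(r/n)/2. By (2),

$$|T_k(y^\omega)-T_k(y)|\le\eta\,T_k(y)\qquad(y=Ax,\ k\ge r).\tag{9}$$

For N_j > r, put f_j = τ_{N_j}((Ax)^ω). These functions satisfy (S1)–(S3) for every α ≥ 1. The sample has Õ(n/(dQ)) rows, so evaluating them throughout a run costs Õ(n + QL).

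It remains to define f_j for N_j ≤ r.

### Proof of Theorem 1(c)

Let ε be a small constant, and take X from Lemma 7. For N_j ≤ r and y = Ax, put

$$f_j=\max\{\tau_{N_j}(y_X),\ \varphi(N_j)\,T_r(y^\omega)/r\}.$$

This is a seminorm. By (9) it is at most (1+η)τ_{N_j}(y), which gives (S2) and (S3). By Lemma 7 and (9),

$$\tau_{N_j}(y)\le\tau_{N_j}(y_X)+13\sqrt d\,\varphi(N_j)T_r(y)/r\le27\sqrt d\,f_j .$$

So we have 27√d-surrogates, and |X| = poly(dΛ). Run the solver with R empty. ∎

## 6. Proof of Theorem 1(b)

### Surrogates for small k

For N_j ≤ r, put

$$f_j(x,\theta)=\tau_{N_j}\big(\max\{|Ax|,\ \theta/\varphi(r)\}\big),\qquad\theta^*=\varphi(r)(Ax^*)^\downarrow_r+2\eta,$$

where the absolute value and the maximum are taken coordinatewise. By (1), θ\* ∈ [0,2].

These functions are convex and satisfy (S1) with α = 1. Since φ(N_j) ≤ φ(r), they satisfy (S3). At (x\*,θ\*), each of the r largest entries rises by at most 2η/φ(r), which gives (S2).

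Consider the 2n linear forms s_i(ξ) = θ ± φ(r)⟨a,x⟩, where a ranges over the rows of A. They are O(ndΛ)-Lipschitz. A row exceeds the threshold θ/φ(r) in absolute value exactly when one of its two forms is negative. So, to evaluate the f_j and a subgradient, it suffices to list the negative forms. We will do this for a whole run in time Õ(nd + poly(d/ε)).

### The sample R

Let R consist of ⌈cdQ²Λ⌉ independent uniform choices among the 2n forms, where c is a large constant. We may assume n ≥ 100r|R|. With probability at least 0.99, R avoids the r rows where |Ax\*| is largest. In that case s_i(ξ\*) ≥ 2η for all i ∈ R, as the solver requires.

Consider the sets {i : s_i(ξ) < η} and {i : χ_i(ξ,ξ′) > v}, for all ξ, ξ′ and v ∈ [0,1). Each is a Boolean combination of at most four halfspaces in the signed row ±a ∈ ℝᵈ. So there are 2^{O(dΛ)} such sets.

By Hoeffding's inequality, with high probability R estimates the density of every one of them within 1/Q. No form in R is below η on P₀, so

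$$\#\{i:\ s_i(\xi)<\eta\}\le2n/Q\qquad\text{for all }\xi\in P_0.\tag{10}$$

Integrating over v gives, for every time interval I = [u,t],

$$\sum_{i=1}^{2n}\chi_i(\xi_u,\xi_t)\ \le\ e_I:=2n\Big(\operatorname*{avg}_{i\in R}\chi_i(\xi_u,\xi_t)+\frac1Q\Big).\tag{11}$$

The algorithm can compute e_I at time t.

Call the intervals [j2^ℓ,(j+1)2^ℓ] *dyadic*. They have O(Λ) possible lengths. For a run with λ ≥ (1+ε)OPT, Lemma 11(3) applied to each length gives

$$\sum_{I\text{ dyadic}}e_I=O(n\Lambda^2).\tag{12}$$

### Tracking the forms

Choose J = O(Λ) so that every integer interval in [0,Q] is a concatenation of at most J dyadic intervals.

For each form i, store its last reset time t_i, the value s_i(ξ_{t_i}), and the scale ρ_i = max{s_i(ξ_{t_i}), η}. All forms are reset at time 0. At time t, reset form i exactly when some dyadic interval [u,t] with u ≥ t_i satisfies

$$|s_i(\xi_t)-s_i(\xi_u)|>\rho_i/(4J).$$

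Decomposing into dyadic intervals shows that, after time t has been processed,

$$|s_i(\xi_u)-s_i(\xi_{t_i})|\le\rho_i/4\qquad(t_i\le u\le t).\tag{13}$$

Maintain the list of forms whose stored value is below η/2. By (13), this list contains every currently negative form, and all its members are currently below η. By (10), it has at most 2n/Q members. Evaluating them at every step therefore costs O(nd) in total.

### Counting the resets

For a dyadic interval I = [u,t], put

$$g_i=(s_i(\xi_t)-s_i(\xi_u))/\rho_i,$$

using the data stored just before time t. If t_i ≤ u, then (13) gives max{s_i(ξ_u),η} ≤ 5ρ_i/4. Hence min{1,g_i²} ≤ 2χ_i(ξ_u,ξ_t).

By (11), the interval I triggers at most 32J²e_I resets. By (12), there are Õ(n) resets in total.

Every form with t_i > u was reset strictly inside I. Therefore

$$\sum_i\min\{1,g_i^2\}\le\Gamma_I:=2e_I+\#\{\text{resets strictly inside }I\}.$$

The algorithm knows Γ_I, and Γ_I ≥ 1. Each reset lies inside O(Λ) dyadic intervals, so Σ_I Γ_I = Õ(n).

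### Finding the resets

It remains to find all i with |g_i| > 1/(4J) in time Õ(dΓ_I). We use CountSketch [8] with bit tests.

For every power of two β < n, keep O(Λ) independent copies of the following structure. Hash the 2n forms randomly into β buckets and give them independent random signs. For each bucket, each bit position of the index i, and each bit value, store the coefficients of the linear form Σ ±s_i/ρ_i. The sum is over the indices in the bucket that have that bit value. Initialization costs Õ(nd), and each reset costs Õ(d).

For the interval I, let β be the least power of two that is at least cΛJ²Γ_I. If β ≥ n, evaluate all forms directly. Otherwise, evaluate the stored sums at ξ_t−ξ_u. In each bucket, decode one candidate index by choosing, for every bit position, the bit value whose sum is larger in absolute value. Test each candidate exactly against the reset rule. In both cases the cost is Õ(dΓ_I).

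To see that this works, fix i with |g_i| > 1/(4J), and fix one copy of the structure.

- The probability that i shares its bucket with another index j having |g_j| ≥ 1 is at most Γ_I/β.
- The contribution of the other indices j with |g_j| < 1 to any one sum in that bucket has second moment at most Γ_I/β. It exceeds 1/(8J) in absolute value with probability at most 64J²Γ_I/β.

The bucket has O(Λ) sums. For large c, none of these events occurs with probability at least ½, and then every bit of i is decoded correctly. The O(Λ) copies therefore find i with high probability.

The reset rule depends only on the iterates. With ties broken by index, the queries up to the first error coincide with those of an error-free execution, which is independent of the hashes and signs. So a union bound covers all queries.

Correctness of the data structure does not use (12). It therefore also holds in runs with smaller λ, which are aborted if they exceed the time budget.

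Finding all resets costs Σ_I Õ(dΓ_I) = Õ(nd). Each run thus takes time Õ(nd + poly(d/ε)), and there are O(Λ) runs. Since the f_j are 1-surrogates, this proves Theorem 1(b). ∎
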